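\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sc}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\vect}{vec}
\DeclareMathOperator{\feed}{feed}
\DeclareMathOperator{\sur}{sur}
\DeclareMathOperator{\End}{End}
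\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}

\title{Near-Linearly Many Unit Updates Force\\ a Turnstile Algorithm to Be a Linear Sketch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li, Nguyen and Woodruff (STOC 2014) showed that a turnstile streaming algorithm can be replaced by a linear sketch, provided it is correct on streams of doubly exponential length. Kallaugher and Price (STOC 2020) showed that some assumption on the length is necessary. Jiang, Liu and Yu (2026) recently reduced the required length to a large polynomial in the dimension. How short the streams may be has remained open.

We show that near-linear length suffices. If an $S$-bit randomized algorithm solves a problem on $\{0,1\}^n$ over streams of $\tilde O(nS^3)$ updates, each of size $\pm1$, then a linear sketch with $O(S)$ rows of $O(\log n)$ bits solves it too. This holds for all promise, approximation and search problems, and extends to larger entries and to strict turnstile streams. The length is optimal up to the factor $\tilde O(S^3)$, since $n$ updates may be needed just to write the input. We also show that a near-logarithmic loss in the number of bits cannot be avoided in general at such lengths.

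The proof places the real input among correlated, Poissonized random updates that later cancel. Its main new component is a linearity test for arbitrary distributions on $\Z^n$ that queries only short vectors.
\end{abstract}

\tableofcontents

\section{Introduction}

We study \emph{turnstile streaming algorithms}. A vector in $\Z^n$ starts at zero and undergoes a sequence of updates, each adding $+1$ or $-1$ to one coordinate. The algorithm reads the updates once using $S$ bits of memory, and then answers a question about the final vector $x$. Almost all known algorithms in this model are \emph{linear sketches}: they draw a matrix $\Theta$, maintain $\Theta x$, and compute the answer from it.

Li, Nguyen and Woodruff~\cite{LNW} explained this phenomenon by turning any turnstile algorithm into a linear sketch. Their theorem became a standard route to lower bounds, since sketches are much easier to reason about than general algorithms. However, it applies only to algorithms that remain correct on streams of doubly exponential length. This is not merely a defect of the proof. Kallaugher and Price~\cite{KP} found a problem for which algorithms on short streams are exponentially more efficient than sketches.

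Jiang, Liu and Yu~\cite{JLY} recently proved the equivalence for streams of polynomial length. Their streams consist of polynomially many batches of Gaussian noise, each of polynomial radius. Even for logarithmic $S$, such a stream is longer than the input by a large power of $n$. Thus it remained possible that, say, on streams of $n^{1.1}$ updates, a nonlinear algorithm could solve in polylogarithmic space a problem whose sketches all have polynomial size. This leads to the following question.

\begin{tcolorbox}[colback=blue!10,colframe=blue!30,halign=center]
Does the equivalence between streaming and sketching hold\\ when the stream is barely longer than the input?
\end{tcolorbox}

We answer it positively for dense inputs. Our proof uses cancelling noise, which also appears in the work of Meir and Paz~\cite{MP} on smoothed analysis of dynamic graph algorithms. They show that hardness survives when the adversary's changes are buried among random ones. To do so, they split the unwanted random changes among three correlated sequences, so that each sequence looks genuine while the changes cancel overall, and they use Poissonization to decouple the numbers of changes. We use such noise to expose the structure of an algorithm.

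\subsection{Main results}

Throughout, inputs satisfy $\|x\|_2\le D$. Table~\ref{tab} compares our main theorem with earlier reductions.

\begin{theorem}[informal, see Theorem~\ref{thm:main}]\label{thm:A}
Suppose an $S$-bit randomized algorithm solves a problem on all streams of at most $\tilde O\big((n+D\sqrt n)\,S^3\big)$ unit updates. Then the problem has a linear sketch with $O(S)$ rows, modulo a number $Q=\poly(n,D)$, whose error probability is larger by an arbitrarily small constant.
\end{theorem}

For $x\in\{0,1\}^n$ the length is $\tilde O(nS^3)$, which is $n^{1+o(1)}$ whenever $S=n^{o(1)}$. More generally, for $D\ge\sqrt n$ the ball of radius $D$ contains vectors that take $\Omega(D\sqrt n)$ updates to write. Hence the length is optimal up to the factor $\tilde O(S^3)$.

\begin{table}[h]
\centering\small
\begin{tabular}{llll}
\toprule
Reference & Updates & Stream length & Resulting sketch\\
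\midrule
\cite{LNW,AHLW} & integer & doubly exponential & $\tilde O(S)$ bits\\
\cite{HLY} & modulo 2 & $O(n^2)$ & $O(S)$ bits\\
\cite{JLY} & $\pm1$ & $\poly(n,D)$ & $O(S)$ rows, $O(S)$ bits\\
Theorem~\ref{thm:main} & $\pm1$ & $\tilde O((n+D\sqrt n)S^3)$ & $O(S)$ rows, $O(S\log(nD))$ bits\\
\bottomrule
\end{tabular}
\caption{Reductions from $S$-bit randomized streaming algorithms to linear sketches.}
\label{tab}
\end{table}

The result extends to the \emph{strict} model, in which the vector is never negative.

\begin{theorem}[informal, see Theorem~\ref{thm:strict}]
For inputs in $\{0,\dots,M\}^n$, the same conclusion holds if the algorithm is correct only on strict streams of length $\tilde O(nMS^4)$.
\end{theorem}

Our sketch has as many rows as that of~\cite{JLY}, but more bits. This difference is inherent to short streams.

\begin{theorem}[informal, see Theorem~\ref{thm:log}]
There is a problem satisfying the hypothesis of Theorem~\ref{thm:A} for which every linear sketch needs $\Omega(S\log(nD)/\log\log(nD))$ bits.
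\end{theorem}

Consequently, lower bounds for sketches transfer to short streams. If a problem on $\{0,1\}^n$ needs sketches of $B$ bits, then on streams of length $\Lambda$ it needs $\tilde\Omega(\min\{B,(\Lambda/n)^{1/3}\})$ bits of space. Corollary~\ref{cor:tri} applies this to triangle counting.

We do not know whether the factor $S^3$ can be removed. We also leave open whether, for sparse inputs, the dimension can be replaced by $\|x\|_1$. As in~\cite{LNW,JLY}, our reduction is non-uniform, and the description of the matrix and the decoder is not charged as space.

\subsection{A technical overview}

Earlier reductions feed the algorithm random noise, and then one batch that moves the vector to $x$. The noise is so wide that this last batch hides $x$. Isotropic noise hides a shift of length $D$ only when its radius is about $D$. For Boolean inputs, this already costs $n^{3/2}$ updates in a single batch.

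We do not try to hide $x$. We fix an input distribution $\cD$ and surround $x$ with decoys built from other samples of $\cD$. The algorithm may be able to read any one of them, but it lacks the memory to learn which one is real.

\paragraph{Step 1: a linearity test with short queries.}
In Section~\ref{sec:test} we construct a distribution $\cT$ on pairs $(a,b)$ of short integer vectors with the following property. If a function $\varphi$ into the unit circle satisfies $\varphi(a+b)\approx\varphi(a)\varphi(b)$ on $\cT$, then $\varphi(x)\approx\exp(2\pi i\,\theta\cdot x)$ on $\cD$, for some $\theta$.

The test has $O(\log(nD))$ levels. A query at level $t$ adds up a Poisson number of signed samples of $\cD$, with mean $4^t$, and divides the sum by $2^t$. All levels therefore have the same second moment. At the top level each sample contributes very little, and a Taylor expansion identifies $\theta$. We then descend to level $0$, which contains $\cD$ itself. Each step doubles the error by rescaling, but halves it by independence, so errors only add up.

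\paragraph{Step 2: the algorithm passes the test.}
In Section~\ref{sec:red} we draw many inputs and test pairs, and feed the algorithm random combinations of them. The vectors $a$, $b$ and $a+b$ resemble the three correlated copies in~\cite{MP}: they obey a linear relation, but a batch contains at most one of them.

The state holds at most $S$ bits about the accumulated coefficients, so in a typical batch it forgets very little. It follows that two batches leading to the same state shift the posterior of the coefficients in almost the same way. This lets us replace a vector $v$ by a \emph{surrogate}, a combination of the other vectors in the batch. Applying a random Fourier character of the posterior to the surrogate gives a value $\varphi(v)$, and the function $\varphi$ passes the test.

\paragraph{Step 3: decoding.}
There are at most $2^S$ surrogates. Hence $O(S)$ such functions, each close to linear by Step 1, suffice to find a good surrogate for $x$. The decoder finishes the stream with this surrogate in place of $x$. Everything it uses has a short description compared with the number of decoys. It is therefore almost independent of the real input, and works for a fresh one.

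\subsection{Related work}

\paragraph{Streaming and sketching.}
The reduction of~\cite{LNW} builds on work of Ganguly~\cite{Gan}, and was extended to strict streams by Ai, Hu, Li and Woodruff~\cite{AHLW}. For updates modulo 2, Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY} treated uniformly random streams, and Hosseini, Lovett and Yaroslavtsev~\cite{HLY} treated worst-case streams of length $O(n^2)$. The closest work to ours is~\cite{JLY}. We share with~\cite{HLY,JLY} the plan of inserting noise, cancelling it, and reading the sketch off Fourier characters of a conditional distribution. Their characters live on the input space. Ours live on a space of coefficients, and the test transfers them to the input space.

The separation of~\cite{KP} for short streams concerns sparse graphs, with far fewer updates than coordinates, so it is consistent with our theorem. That paper also gives a short-stream equivalence for deterministic algorithms that compute total functions. Theorem~\ref{thm:log} is based on the sampling idea of Jayaram and Woodruff~\cite{JW}.

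\paragraph{Linearity testing.}
The three-query test is due to Blum, Luby and Rubinfeld~\cite{BLR}. Fleming and Yoshida~\cite{FY} gave a distribution-free test for exact linearity over $\R^n$. We need a test for approximate equalities modulo 1, with integer queries of small norm. On Boolean cubes we use the product-state test of Harrow and Montanaro~\cite{HM}, with the inductive analysis of Soleimanifar and Wright~\cite{SW}.

\paragraph{Cancelling noise.}
The three-copy cancellation in~\cite{MP} goes back to Henzinger, Lincoln and Saha~\cite{HLS}. The Poissonized treatment, with noise matched to the adversary's strategy, is from~\cite{MP}. We borrow the idea of Poissonization but use no theorem of either paper.

\section{Preliminaries}

Fix $n\ge1$ and $D\ge1$. A \emph{problem} consists of a set $X\subseteq\{x\in\Z^n:\|x\|_2\le D\}$, a finite set of outputs, and a set of \emph{valid} outputs for each $x\in X$. A \emph{stream} is a sequence of updates, each adding $\pm1$ to one coordinate. It is \emph{strict} if all its prefixes sum to nonnegative vectors.

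\begin{definition}[streaming algorithm]
An \emph{$S$-bit algorithm}, for an integer $S\ge1$, is a distribution over deterministic automata with at most $2^S$ states. Each automaton has a start state, a transition for every state and update, and an output for every state. The algorithm has \emph{error $\delta$ on length $\Lambda$} if, for every stream of at most $\Lambda$ updates whose sum $x$ is in $X$, its output is valid for $x$ with probability at least $1-\delta$.
\end{definition}

Randomness is free in this definition. An algorithm that tosses fresh coins, or whose transitions depend on the position in the stream, takes this form after adding a counter of $O(\log\Lambda)$ bits.

\begin{definition}[linear sketch]
A \emph{linear sketch with $d$ rows modulo $Q$} is a distribution over pairs consisting of a matrix $\Theta\in\Z_Q^{d\times n}$ and a decoder from $\Z_Q^d$ to the outputs. It has \emph{error $\delta$} if, for every $x\in X$, the decoder's output on $\Theta x$ is valid with probability at least $1-\delta$. Its size is $d\log_2Q$ bits.
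\end{definition}

Let $\Sc$ be the complex unit circle and $\ee(t)=\exp(2\pi it)$. Put $\ph(z)=z/|z|$ and $\ph(0)=1$, so that $\ph(z)$ is a nearest point of $\Sc$ to $z$. For a complex random variable $Z$, write $\|Z\|=(\E|Z|^2)^{1/2}$ and $\sd(Z)=\|Z-\E Z\|$. Norms of vectors always carry a subscript. Entropies are in nats, and $\SD$ is statistical distance. Constants in $O(\cdot)$ are absolute unless indicated. The standard facts we use appear in Appendix~\ref{app}.

\section{A linearity test with short queries}\label{sec:test}

This section proves the following theorem.

\begin{theorem}\label{thm:test}
Let $\cD$ be a distribution on $\{x\in\Z^n:\|x\|_2\le D\}$, and let $L\ge5$ be an integer with $2^L\ge(D\sqrt n)^3$. There is a distribution $\cT$ on pairs $(a,b)\in\Z^n\times\Z^n$ with the following properties.
\begin{enumerate}
\item $\E\|a\|_2^2+\E\|b\|_2^2=O(D^2+n)$.
\item If $M\ge1$ and $\|x\|_\infty\le M$ on the support of $\cD$, then every coordinate $y$ of $a$ or $b$ satisfies $\E\exp(|y|/4M)=O(1)$.
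\item For $\varphi:\Z^n\to\Sc$, let $\err(\varphi)=\E_{\cT}|\varphi(a+b)-\varphi(a)\varphi(b)|^2$. For every such $\varphi$ there is $\theta\in2^{-L}\Z^n$ with
\[
\E_{x\sim\cD}|\varphi(x)-\ee(\theta\cdot x)|^2=O\big(L^4\err(\varphi)+2^{-L/2}\big).
\]
\end{enumerate}
\end{theorem}

\subsection{Boolean cubes}

We begin with a consequence of the product-state test~\cite{HM}. For completeness we include its proof, following~\cite{SW}.

\begin{lemma}\label{lem:cube}
Let $u\in\{0,1\}^N$ have independent coordinates with means in $(0,1)$, and let $u'$ be an independent copy. Suppose $\varphi:\{0,1\}^N\to\Sc$ and $\Phi:\{0,1,2\}^N\to\C$ satisfy $\|\varphi(u)\varphi(u')-\Phi(u+u')\|\le\tau$. Then there are $\gamma_0,\dots,\gamma_N\in\Sc$ with
$\|\varphi(u)-\gamma_0\prod_{i\ge1}\gamma_i^{u_i}\|\le5\tau$.
\end{lemma}

\begin{proof}
For a unit vector $f\in(\C^2)^{\otimes N}$, project $f\otimes f$ onto the vectors that are invariant under each of the $N$ swaps $u_i\leftrightarrow u_i'$. Let $p(f)$ be the squared norm of the projection. We first show that some unit product vector $g$ satisfies
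\begin{equation}\label{eq:prod}
p(f)\le\big(2+|\langle f,g\rangle|^4\big)/3 .
\end{equation}
For $N=1$ take $g=f$. Otherwise, take a Schmidt decomposition $f=\sqrt\lambda\,g_1\otimes f_1+\sqrt{1-\lambda}\,g_2\otimes f_2$ across the first coordinate, with $\lambda\ge1/2$. Symmetrizing the first coordinate turns $f\otimes f$ into
\[
\lambda\,g_1g_1\otimes f_1f_1+(1-\lambda)\,g_2g_2\otimes f_2f_2
+\sqrt{\lambda(1-\lambda)}\;\frac{g_1g_2+g_2g_1}{2}\otimes(f_1f_2+f_2f_1),
\]
where juxtaposition denotes a tensor product. The three terms have orthogonal first factors, so they stay orthogonal when the other coordinates are symmetrized. Hence
\[
p(f)\le\lambda^2p(f_1)+(1-\lambda)^2+\lambda(1-\lambda)=\lambda^2p(f_1)+1-\lambda .
\]
Let $g'$ be given by induction for $f_1$, and put $g=g_1\otimes g'$. Then $|\langle f,g\rangle|^4=\lambda^2|\langle f_1,g'\rangle|^4$. Now \eqref{eq:prod} follows from $2\lambda^2-3\lambda+1\le0$, which holds on $[1/2,1]$.

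Let $\mu$ be the law of $u$ and $f=\varphi\sqrt\mu$. The vector $\Phi(u+u')\sqrt{\mu(u)\mu(u')}$ is invariant under the swaps, and is within $\tau$ of $f\otimes f$. Thus $p(f)\ge1-\tau^2$. After multiplying $g$ by a phase, \eqref{eq:prod} gives $\langle f,g\rangle\ge1-3\tau^2$, that is, $\|\varphi(u)-g(u)/\sqrt{\mu(u)}\|\le\sqrt6\,\tau$. The function $g/\sqrt\mu$ is a product of functions of single coordinates. Replacing each factor by its phase gives a function of the required form. It is pointwise a nearest point of $\Sc$ to $g/\sqrt\mu$, so the distance at most doubles.
\end{proof}

\subsection{The test}

\paragraph{The levels.}
Let $\cD^\pm$ be the law of a sample of $\cD$ with a uniformly random sign. For $0\le t\le L$, let
\[
c_t=2^{-t}\sum_{i=1}^{N_t}x^{(i)},\qquad N_t\sim\mathrm{Pois}(4^t),\quad x^{(i)}\sim\cD^\pm\text{ independently}.
\]
Then $\E\|c_t\|_2^2\le D^2$. By additivity of the Poisson distribution, half the sum of four independent copies of $c_t$ is distributed as $c_{t+1}$.

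Let $\mathcal L$ be the following list of random pairs of real vectors.
\begin{itemize}
\item The pair $(x,0)$ with $x\sim\cD$, and a pair of two independent copies of $c_L$.
\item For each $t<L$, the pairs $(c^1,c^2)$ and $(c^1+c^2,c^3+c^4)$, where $c^1,\dots,c^4$ are independent copies of $c_t$.
\item For each $t<L$, the pair $(c_{t+1},c_{t+1})$, with the same vector twice.
\end{itemize}

\paragraph{Rounding.}
Let $U,U'$ be independent and uniform in $[0,1)^n$. Given a random real pair $(w,w')$ independent of them, put $y=w+U$, $y'=w'+U'$ and $\kappa=\fl{y+y'}-\fl y-\fl{y'}$. The fractional parts of $y$ and $y'$ are independent and uniform. Hence the carry vector $\kappa$ is uniform in $\{0,1\}^n$, whatever $w$ and $w'$ are. The two \emph{checks} of $(w,w')$ are the random integer pairs
\[
(\fl y,\fl{y'})\qquad\text{and}\qquad(\fl y+\fl{y'},\kappa).
\]

\paragraph{The distribution $\cT$.}
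For each $(c,c')\in\mathcal L$, take the checks of $(c,c')$, $(c,0)$, $(c',0)$ and $(c+c',0)$. Add the \emph{cube check}, a pair of independent uniform vectors in $\{0,1\}^n$. Let $\cT$ be the uniform mixture of these $O(L)$ checks.

In every check, each of $a$ and $b$ is within $\ell_\infty$-distance 2 of a sum of at most four vectors, each distributed as $x$ or as some $c_t$. This gives item 1 of Theorem~\ref{thm:test}. Under the assumption of item 2, a coordinate $y$ of $c_t$ satisfies
$\E\exp(\pm y/M)\le\exp(4^t(\cosh 2^{-t}-1))\le e$. Item 2 follows by convexity.

\subsection{Analysis}

Fix $\varphi$. Choose $\tau\ge2^{-L/3}$ with $\tau^2=O(L\err(\varphi)+2^{-2L/3})$ such that $\|\varphi(a+b)-\varphi(a)\varphi(b)\|\le\tau$ for every check. We may assume that $L^3\tau^2$ is below a small absolute constant, as otherwise item 3 is trivial.

Apply Lemma~\ref{lem:cube} to the cube check. It gives $\theta_0\in\R^n$ and $\gamma\in\Sc$ such that the function $\psi(v)=\varphi(v)\ee(-\theta_0\cdot v)$ satisfies $\|\psi(u)-\gamma\|\le5\tau$ for uniform $u\in\{0,1\}^n$. The function $\psi$ has the same error as $\varphi$ on every check. The first check of $(0,0)$ is the pair $(0,0)$, so $|\psi(0)-1|\le\tau$.

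We extend $\psi$ to real vectors $w$ by
\[
\Psi(w)=\psi(\fl w),\qquad h(w)=\bar\gamma\,\E_{U,U'}\Psi(w+U+U'),\qquad\chi(w)=\ph(h(w)).
\]
If $w_i$ has fractional part $f$, then $\fl{w_i+U_i+U'_i}$ takes three consecutive values, with probabilities $(1-f)^2/2$, $1/2+f(1-f)$ and $f^2/2$. Viewed as functions of $w_i$, the probabilities of the integer values are continuously differentiable. Their first derivatives have absolute sum at most 2, and their piecewise second derivatives have absolute sum at most 4. Therefore
\begin{equation}\label{eq:smooth}
|h|\le1,\qquad\|\nabla h\|_\infty\le2,\qquad|h(w+v)-h(w)-\nabla h(w)\cdot v|\le2\|v\|_1^2 .
\end{equation}

\begin{claim}[the extension is almost multiplicative]\label{cl:ext}
For every $(c,c')\in\mathcal L$ and $w\in\{c,c',c+c'\}$, each of
\[
\|\chi(w)-h(w)\|,\qquad\|\chi(w)-\Psi(w+U)\|,\qquad\|\chi(c+c')-\chi(c)\chi(c')\|
\]
is $O(\tau)$.
\end{claim}

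\begin{proof}
If a real pair $(w,w')$ is checked, then its two checks and the uniformity of the carry give
\begin{equation}\label{eq:carry}
\|\bar\gamma\,\Psi(w+w'+U+U')-\Psi(w+U)\Psi(w'+U')\|\le7\tau .
\end{equation}
Let $Z=\bar\gamma\,\Psi(w+U+U')$. Applying \eqref{eq:carry} to $(w,0)$ and using $\Psi(U')=\psi(0)$, we get $\|Z-\Psi(w+U)\|\le8\tau$. By symmetry, $\|Z-\Psi(w+U')\|\le8\tau$.

Given $w$, the variables $\Psi(w+U)$ and $\Psi(w+U')$ are independent and identically distributed. As they are within $16\tau$ of each other, each is within $16\tau$ of its conditional mean. So $Z$ is within $24\tau$ of a function of $w$, and hence of its own conditional mean $h(w)$. Since $|Z|=1$, we have $|\chi(w)-h(w)|\le|Z-h(w)|$ pointwise.

Thus $\chi(w)$, $h(w)$, $Z$ and $\Psi(w+U)$ are all within $O(\tau)$ of one another. The last bound of the claim now follows from \eqref{eq:carry} for $(c,c')$.
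\end{proof}

Next we show that $\chi$ is almost linear at the top level. Poissonization turns this level into a Boolean cube.

\begin{claim}[the top level]\label{cl:top}
There is $\eta\in\R^n$ such that $\sd\big(\chi(c_L)\,\ee(-\eta\cdot c_L)\big)=O(\tau)$.
\end{claim}

\begin{proof}
Take a large integer $N$. For each $x$ in the support of $\cD^\pm$, create $N$ indices $i$ with vector $w_i=2^{-L}x$ and probability $p_i=4^L\cD^\pm(x)/N$. Let the $u_i$ be independent bits with means $p_i$, and put $c(u)=\sum_iu_iw_i$. By Fact~\ref{f:pois}, $\SD(c(u),c_L)\le\sum_ip_i^2$. We take $N$ so large that all errors that tend to zero with $N$ are absorbed in $O(\tau)$.

Put $\lambda=2^{-2L/3}$. Then $\|w_i\|_1\le2^{-L}D\sqrt n\le\lambda$, and
\begin{equation}\label{eq:second}
\sum_ip_i\lambda^4=4^L\lambda^4=2^{-2L/3}\le\tau^2 .
\end{equation}

Apply Claim~\ref{cl:ext} to two independent copies of $c_L$, and then Lemma~\ref{lem:cube} to $\chi(c(u))$. We obtain $G(u)=\gamma_0\prod_i\gamma_i^{u_i}$ with $\|\chi(c(u))-G(u)\|=O(\tau)$. The variable $Z=h(c(u))\overline{G(u)}$ then satisfies $\|Z-1\|=O(\tau)$. Let
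\[
m=\E Z,\qquad g=\E\big[\nabla h(c(u))\,\overline{G(u)}\big]\in\C^n,\qquad\zeta_i=(g\cdot w_i)/m .
\]
We have $|m|\ge1/2$ and $\|g\|_\infty\le2$, so $|\zeta_i|\le4\lambda\le1/2$.

Conditioning on $u_i=0$ changes the law of $u$ by $p_i$. Together with \eqref{eq:smooth}, this gives
\begin{align*}
\E[Z\mid u_i=0]&=m+O(p_i),\\
\E[Z\mid u_i=1]&=\bar\gamma_i\,\E\big[h(c(u)+w_i)\overline{G(u)}\big]+O(p_i)=\bar\gamma_i\,m(1+\zeta_i)+O(\lambda^2+p_i).
\end{align*}
The functions $(u_i-p_i)/\sqrt{p_i(1-p_i)}$ are orthonormal and have mean zero. By Bessel's inequality,
\[
\sum_ip_i(1-p_i)\,\big|\E[Z\mid u_i=1]-\E[Z\mid u_i=0]\big|^2\le\sd(Z)^2=O(\tau^2).
\]
Using \eqref{eq:second}, we conclude that $\sum_ip_i|\gamma_i-(1+\zeta_i)|^2=O(\tau^2)$.

Set $\eta=\mathrm{Im}(g/m)/2\pi$. Since $\arg(1+\zeta_i)=\mathrm{Im}\,\zeta_i+O(\lambda^2)$, we have $\ph(1+\zeta_i)=\ee(\eta\cdot w_i)+O(\lambda^2)$. Also, $|\gamma_i-\ph(1+\zeta_i)|\le2|\gamma_i-(1+\zeta_i)|$. Another use of \eqref{eq:second} yields
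\[
\sum_ip_i\,|\gamma_i\,\ee(-\eta\cdot w_i)-1|^2=O(\tau^2).
\]
Finally, $G(u)\ee(-\eta\cdot c(u))$ is a constant times the product of the independent unit variables $(\gamma_i\ee(-\eta\cdot w_i))^{u_i}$. By Fact~\ref{f:var}, its variance is at most the last sum. The claim follows.
\end{proof}

Let $\xi(w)=\chi(w)\ee(-\eta\cdot w)$ and $v_t=\sd(\xi(c_t))$. The function $\xi$ satisfies the last bound of Claim~\ref{cl:ext}, just as $\chi$ does.

\begin{claim}[descending the levels]\label{cl:desc}
$v_0=O(L\tau)$.
\end{claim}

\begin{proof}
Fix $t<L$. Let $c^1,\dots,c^4$ be independent copies of $c_t$, and let $c=(c^1+\dots+c^4)/2$, which is distributed as $c_{t+1}$. By Claim~\ref{cl:ext}, both $\xi(c)^2$ and $\prod_i\xi(c^i)$ are within $O(\tau)$ of $\xi(2c)$. By Fact~\ref{f:var}, the first has standard deviation at most $2v_{t+1}$, and the second has variance $1-(1-v_t^2)^4$. So there is an absolute constant $C$ such that $v_L\le C\tau$ and
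\[
1-(1-v_t^2)^4\le y_t:=4(v_{t+1}+C\tau)^2 .
\]
If $y_t\le1/L$, then $4v_t^2\le-4\ln(1-v_t^2)\le-\ln(1-y_t)\le y_t(1+y_t)$, and hence
\[
v_t\le(v_{t+1}+C\tau)(1+1/L).
\]
Downward induction gives $v_t\le C\tau(L-t+1)(1+1/L)^{L-t}$. Indeed, this bound for $t+1$ implies $y_t=O(L^2\tau^2)$, which is at most $1/L$ because $L^3\tau^2$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Only item 3 remains. With probability $1/e$, the sum defining $c_0$ is empty. With probability $1/(2e)$, it is a single sample of $\cD$ with a positive sign. By Claim~\ref{cl:desc}, both $\xi(0)$ and $\xi(x)$, for $x\sim\cD$, are therefore within $O(L\tau)$ of $\E\xi(c_0)$.

For an integer vector $w$ we have $\Psi(w+U)=\psi(w)$. So Claim~\ref{cl:ext} for the pair $(x,0)$ gives $\xi(0)=1+O(\tau)$ and $\|\chi(x)-\psi(x)\|=O(\tau)$. Altogether,
\[
\|\varphi(x)-\ee((\theta_0+\eta)\cdot x)\|^2=O(L^2\tau^2)=O\big(L^4\err(\varphi)+2^{-L/2}\big).
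\]
Rounding $\theta_0+\eta$ to $2^{-L}\Z^n$ changes its inner product with $x$ by at most $2^{-L}D\sqrt n\le2^{-2L/3}$.
\end{proof}

\section{From a streaming algorithm to a sketch}\label{sec:red}

Fix a problem, a distribution $\cD$ on $X$, and a space bound $S<n$. We construct one random stream whose sum is distributed as $\cD$, and prove the following lemma about it. The stream and the parameters $d,Q$ depend on a large integer constant $K$.

\begin{lemma}\label{lem:red}
For every $\eps>0$ there is $K$, depending only on $\eps$, such that the following holds. Suppose an $S$-bit algorithm errs with probability at most $\delta$ on the random stream of Section~\ref{sec:stream}. Then there are a matrix $\Theta\in\Z_Q^{d\times n}$ and a decoder that err with probability at most $\delta+\eps$ on $x\sim\cD$.
\end{lemma}

\subsection{The setting}

\paragraph{Parameters.}
We write $o_K(1)$ for a quantity bounded by a function of $K$ alone that tends to zero as $K$ grows. Set
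\begin{gather*}
L=\lceil3\log_2(D\sqrt n)\rceil+K,\qquad Q=2^L,\qquad d=KS,\qquad r=KSL^4,\\
q=2Kr^2+1,\qquad B=2S+(d+3)r\lceil\log_2q\rceil,\qquad R=r+KBL^8 .
\end{gather*}
Since $S<n$, we have $\log q=O_K(L)$. Thus
\begin{equation}\label{eq:par}
q=O_K(S^2L^8),\qquad R=O_K(S^2L^{13}).
\end{equation}
Let $\cT$ be the test of Theorem~\ref{thm:test} for $\cD$ and $L$.

\paragraph{Slots.}
For each $k\in[R]$, independently draw $z_k=(x_k,a_k,b_k)$ from $\cD\times\cT$. Write $z=(z_1,\dots,z_R)$. A matrix of coefficients $A\in\Z^{R\times3}$ represents the vector
\[
\vect(A)=\sum_k\big(A_{k1}x_k+A_{k2}a_k+A_{k3}b_k\big).
\]
For $P\subseteq[R]$, let $A_P$ be $A$ with the rows outside $P$ set to zero, and let $A_{-P}=A-A_P$.

\paragraph{Probes.}
A \emph{probe} $(k,u)$ is the matrix whose only nonzero row is row $k$, which equals
\[
u\in\{(1,0,0),\ (0,1,0),\ (0,0,1),\ (0,1,1)\}.
\]
The four probes of slot $k$ represent $x_k$, $a_k$, $b_k$ and $a_k+b_k$. A \emph{design} is a sequence $\Delta=(\pi_1,\dots,\pi_r)$ of probes from distinct slots. A \emph{random increment} is $\sum_i\beta_i\pi_i$, for a uniformly random design and independent uniform $\beta\in\{0,1\}^r$.

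\paragraph{Batches.}
To \emph{feed} a vector $v$ is to go through the coordinates in order, and issue $|v_i|$ updates with the sign of $v_i$ to coordinate $i$. For a fixed automaton, $\feed(s,v)$ is the state reached in this way from state $s$.

\subsection{The reduction}\label{sec:stream}

\begin{tcolorbox}[colback=white,title=The random stream]
\begin{enumerate}
\item Draw the slots $z$. Draw $A_0$ uniformly from the box $\{-\frac{q-1}2,\dots,\frac{q-1}2\}^{R\times3}$, and feed $\vect(A_0)$.
\item Draw $J$ uniformly from $\{0,\dots,r-1\}$. For $j=1,\dots,J$, draw a random increment $Y_j$ and feed $\vect(Y_j)$. Put $A=A_0+Y_1+\dots+Y_J$.
\item Draw a fresh design $\Delta=(\pi_1,\dots,\pi_r)$. Let $P$ be the set of slots of $\pi_1,\dots,\pi_{r-1}$. Let $k$ be the slot of $\pi_r$, and let $\pi^*=(k,(1,0,0))$.
\item Feed $-\vect((A-\pi^*)_{-P})$, and then feed $-\vect((A-\pi^*)_P)$.
\end{enumerate}
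\end{tcolorbox}

The stream sums to $\vect(\pi^*)=x_k$, which is distributed as $\cD$. It does not depend on the algorithm's randomness. By averaging, we may fix one automaton that errs on it with probability at most $\delta$.

Let $s$ be the state after step 2. Let $\Gamma=\Z_q^{R\times3}$, and let $\bar A\in\Gamma$ be $A$ modulo $q$. Denote by $\nu$ the conditional law of $\bar A$ given $(J,z,s)$. For $W\in\Z^{R\times3}$, define
\[
\|W\|_\nu=\big\|\sqrt{\nu(\cdot-W)}-\sqrt\nu\,\big\|_2 .
\]
This quantity is at most $\sqrt2$, is symmetric, and satisfies the triangle inequality. The squared Fourier coefficients of the unit vector $\sqrt\nu$ form a distribution $\omega$ on the characters $\alpha:\Gamma\to\Sc$. By Parseval's identity,
\begin{equation}\label{eq:pars}
\|W\|_\nu^2=\E_{\alpha\sim\omega}|\alpha(W)-1|^2 .
\end{equation}

\subsection{Analysis}

We first examine what would happen if one more increment were fed, using the design $\Delta$. For $\beta\in\{0,1\}^r$, put $Y(\beta)=\sum_i\beta_i\pi_i$ and $m(\beta)=\feed(s,\vect(Y(\beta)))$.

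\begin{claim}[colliding increments are close]\label{cl:loss}
Given $(J,z,s,\Delta)$, let $\beta$ be uniform in $\{0,1\}^r$, and let $\beta'$ be uniform subject to $m(\beta')=m(\beta)$. Then $\E\|Y(\beta)-Y(\beta')\|_\nu^2\le2S/r$.
\end{claim}

\begin{proof}
Imagine running step 2 for $r$ increments. Let $s_j$ be the state after $j$ of them, and let $\bar A_j$ be the coefficient matrix modulo $q$. Put $h_j=H(\bar A_j\mid z,s_j)$. As $\bar A_0$ is uniform and independent of $z$, we have $h_0\ge\ln|\Gamma|-S$. Also, $h_r\le\ln|\Gamma|$.

Let $(\Delta,\beta)$ describe increment $j+1$. This pair is independent of $(z,s_j,\bar A_j)$, and $s_{j+1}$ is a function of $(z,s_j,\Delta,\beta)$. Therefore
\[
I(\beta;\bar A_{j+1}\mid z,s_j,\Delta,s_{j+1})=H(\bar A_{j+1}\mid z,s_j,\Delta,s_{j+1})-h_j\le h_{j+1}-h_j .
\]
Averaged over $j=J$, the right side is at most $S/r$. The left side is the expected divergence of $\nu(\cdot-Y(\beta))$ from its conditional mean $\bar\nu$ given $(J,z,s,\Delta,m(\beta))$. By Fact~\ref{f:info},
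\[
\E\big\|\sqrt{\nu(\cdot-Y(\beta))}-\sqrt{\bar\nu}\,\big\|_2^2\le S/r .
\]
Under the same conditioning, $\beta$ and $\beta'$ are independent and identically distributed. The claim follows from the first item of Fact~\ref{f:var}.
\end{proof}

\paragraph{Surrogates.}
Let $v_i=\vect(\pi_i)$ for $i<r$. Using a random seed $\rho$, independent of everything else, make the following choices.
\begin{itemize}
\item Choose $\beta^\circ$ uniformly from $\{0,1\}^{r-1}$.
\item Independently, for each state $m$, choose $\beta^m$ uniformly among the $\beta\in\{0,1\}^{r-1}$ with $\feed(s,\sum_{i<r}\beta_iv_i)=m$. If there is none, put $\beta^m=0$.
\end{itemize}
The \emph{surrogate} of a vector $v\in\Z^n$ is
\[
\sur(v)=\sum_{i<r}(\beta^m_i-\beta_i^\circ)\,\pi_i,\qquad\text{where }m=\feed\Big(s,\ v+\sum_{i<r}\beta_i^\circ v_i\Big).
\]
The map $\sur$ is determined by $s$, $\rho$, the probes $\pi_1,\dots,\pi_{r-1}$ and the contents of the slots in $P$. Its range $\mathcal C$ has at most $2^S$ elements, all supported on the rows in $P$.

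\begin{claim}[a probe is close to its surrogate]\label{cl:sur}
For each of the four rows $u$, the probe $\pi=(k,u)$ satisfies $\E\|\pi-\sur(\vect(\pi))\|_\nu^2=O(S/r)$.
\end{claim}

\begin{proof}
The row of $\pi_r$ is uniform among the four options and independent of everything else. So it suffices to prove the bound for $\pi=\pi_r$, at the cost of a factor 4.

Given $(J,z,s,\Delta)$, let $p_0$ and $p_1$ be the laws of $m(\beta)$ conditioned on $\beta_r=0$ and $\beta_r=1$, and let $p=(p_0+p_1)/2$. The bits of $\beta$ are independent, and the experiment is symmetric in the $r$ positions. By Fact~\ref{f:info},
\[
\tfrac14\,\E\|\sqrt{p_0}-\sqrt{p_1}\|_2^2\le I(\beta_r;m(\beta)\mid J,z,s,\Delta)\le S/r .
\]
Call a state $m$ \emph{bad} if $p_1(m)>4p_0(m)$. In that case $p_1(m)\le4(\sqrt{p_1(m)}-\sqrt{p_0(m)})^2$. The state used to define $\sur(\vect(\pi_r))$ has law $p_1$, so it is bad with probability at most $16S/r$. This event contributes at most $32S/r$ to the expectation.

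If this state $m$ is not bad, then $\beta=(\beta^\circ,1)$ and $\beta'=(\beta^m,0)$ both lead to $m$, and
\[
\pi_r-\sur(\vect(\pi_r))=Y(\beta)-Y(\beta').
\]
Each such pair $(\beta,\beta')$ occurs here with probability $4\cdot2^{-2r}/p_0(m)$. In Claim~\ref{cl:loss} it occurs with probability $2^{-2r}/p(m)$. The ratio is $4p(m)/p_0(m)\le10$, so these pairs contribute at most $20S/r$.
\end{proof}

\paragraph{The context.}
Given $(J,z,s)$, draw $\alpha_1,\dots,\alpha_d$ from $\omega$, independently of each other and of $(\bar A,\Delta,\rho)$. Define
\[
\varphi_l(v)=\alpha_l(\sur(v)),\qquad l\in[d].
\]
For $W\in\Gamma$, let $[W]$ be its representative in the box of step 1. Put $s^*=\feed(s,-\vect([\bar A]_{-P}))$. The \emph{context} $\cK$ consists of two parts:
\begin{align*}
\cK_1&=\big(\pi_1,\dots,\pi_{r-1},\ (z_{k'})_{k'\in P},\ \rho\big),\\
\cK_2&=\big(s,\ s^*,\ \bar A_P,\ (\alpha_l(\pi_i))_{l\le d,\,i<r}\big).
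\end{align*}
The context determines $\mathcal C$, the values of each $\alpha_l$ on $\mathcal C$, and each function $\varphi_l$. Character values are $q$-th roots of unity, so given $\cK_1$ the part $\cK_2$ can be written in $B$ bits.

\begin{claim}[the context barely depends on the real slot]\label{cl:ind}
Let $z'\sim\cD\times\cT$ be independent of $\cK$. Then $\SD\big((\cK,z_k),(\cK,z')\big)\le K^{-1/2}L^{-4}$.
\end{claim}

\begin{proof}
Condition on $\cK_1$. The $R-r+1$ slots outside $P$ are independent with law $\cD\times\cT$. By Fact~\ref{f:info}, $\sum_{k'\notin P}I(z_{k'};\cK_2\mid\cK_1)\le B$. The index $k$ is uniform outside $P$ and independent of $(z,\cK_2)$, since $\cK_2$ does not involve $\pi_r$. By Pinsker's and Jensen's inequalities, the distance is at most $\sqrt{B/(R-r+1)}$.
\end{proof}

For each $l$, let $\theta_l\in2^{-L}\Z^n$ minimize $\E_{x\sim\cD}|\varphi_l(x)-\ee(\theta_l\cdot x)|^2$, with ties broken by a fixed rule. Note that $\theta_l$ is determined by $\varphi_l$.

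\begin{claim}[linearity]\label{cl:lin}
For each $l$, we have $\E|\varphi_l(x_k)-\ee(\theta_l\cdot x_k)|^2=o_K(1)$.
\end{claim}

\begin{proof}
By \eqref{eq:pars} and Claim~\ref{cl:sur}, every probe $\pi$ of slot $k$ satisfies $\E|\varphi_l(\vect(\pi))-\alpha_l(\pi)|^2=O(S/r)$. The probe representing $a_k+b_k$ is the sum of the probes representing $a_k$ and $b_k$, and $\alpha_l$ is a character. Hence
\[
\E|\varphi_l(a_k+b_k)-\varphi_l(a_k)\varphi_l(b_k)|^2=O(S/r).
\]
The integrand is a function of $(\cK,z_k)$ with values in $[0,4]$. By Claim~\ref{cl:ind}, we may replace $z_k$ by a fresh slot, which gives
\[
\E\,\err(\varphi_l)=O(S/r+K^{-1/2}L^{-4})=O(K^{-1/2}L^{-4}).
\]
Theorem~\ref{thm:test} now bounds $\E|\varphi_l(x)-\ee(\theta_l\cdot x)|^2$ by $O(K^{-1/2}+2^{-K/2})$, for $x\sim\cD$ independent of $\cK$. A second use of Claim~\ref{cl:ind} replaces $x$ by $x_k$.
\end{proof}

\paragraph{The sketch.}
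Let $\Theta$ have rows $Q\theta_1,\dots,Q\theta_d$ modulo $Q$. From $\Theta x$ the decoder reads the values $\ee(\theta_l\cdot x)$. It finds $\widehat W\in\mathcal C$ that minimizes
\[
\sum_l|\alpha_l(\widehat W)-\ee(\theta_l\cdot x)|^2,
\]
with ties broken by a fixed rule. It then returns the output of the state
\[
\feed\big(s^*,-\vect([\bar A-\widehat W]_P)\big).
\]
Both the matrix and the decoder are determined by $\cK$.

\begin{claim}[correctness]\label{cl:cor}
On $\Theta x_k$, the decoder's output is valid for $x_k$ with probability at least $1-\delta-o_K(1)$.
\end{claim}

\begin{proof}
We first show that $\widehat W$ is close to $\pi^*$. Write $W^*=\sur(x_k)$, and let $\|W\|_\alpha^2=\frac1d\sum_l|\alpha_l(W)-1|^2$ be the empirical version of \eqref{eq:pars}. Since $W^*\in\mathcal C$, the choice of $\widehat W$ and the triangle inequality give
\[
\|\widehat W-W^*\|_\alpha^2\le\frac4d\sum_l|\varphi_l(x_k)-\ee(\theta_l\cdot x_k)|^2 .
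\]
By Claim~\ref{cl:lin}, the right side has expectation $o_K(1)$.

Given $(J,z,s,\Delta,\rho)$, the set $\mathcal C$ and the matrix $W^*$ are fixed, and the $\alpha_l$ are independent samples of $\omega$. By Hoeffding's inequality and a union bound,
\[
\|W-W^*\|_\nu^2\le\|W-W^*\|_\alpha^2+K^{-1/4}\qquad\text{for all }W\in\mathcal C,
\]
except with probability $2^S\exp(-\sqrt K\,S/8)=o_K(1)$. Together with Claim~\ref{cl:sur}, this yields
\begin{equation}\label{eq:close}
\E\|\pi^*-\widehat W\|_\nu=o_K(1).
\end{equation}

For $W\in\Gamma$, let $\End(W)$ be the output obtained from state $s$ by feeding $-\vect([W]_{-P})$ and then $-\vect([W]_P)$. As $\widehat W$ is supported on $P$, the decoder returns $\End(\bar A-\widehat W)$.

The algorithm returns $\End(\bar A-\pi^*)$ on the random stream, unless $A-\pi^*$ lies outside the box. The matrix $A-\pi^*-A_0$ is independent of $A_0$, and the absolute values of its entries sum to at most $2r^2$. So this exception has probability at most $2r^2/q\le1/K$.

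Finally, condition on $(J,z,s,\Delta,\rho,\alpha_1,\dots,\alpha_d)$. This fixes $x_k$, $\pi^*$, $\widehat W$ and the function $\End$, while $\bar A$ still has law $\nu$. By Fact~\ref{f:info}, the statistical distance between $\bar A-\pi^*$ and $\bar A-\widehat W$ is at most $\|\pi^*-\widehat W\|_\nu$. By \eqref{eq:close}, the decoder and the algorithm have the same success probability up to $o_K(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:red}]
The event in Claim~\ref{cl:cor} is determined by $(\cK,x_k)$. By Claim~\ref{cl:ind}, its probability changes by $o_K(1)$ when $x_k$ is replaced by an independent sample of $\cD$. Choose $K$ so that the total loss is at most $\eps$, and fix the best value of $\cK$.
\end{proof}

\section{Putting it all together}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C$ such that the following holds. Suppose a problem on vectors $x\in\Z^n$ with $\|x\|_2\le D$ has an $S$-bit algorithm with error $\delta$ on length
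\[
\Lambda=C\,(n+D\sqrt n)\,S^3\log_2^{15}(2nD).
\]
Then it has a linear sketch with error $\delta+\eps$ and at most $CS$ rows, modulo some $Q\le C(nD)^3$.
\end{theorem}

\begin{proof}
Take $K$ from Lemma~\ref{lem:red} for $\eps/2$. If $S\ge n$, the identity matrix modulo $Q$ determines $x$ and has at most $S$ rows. So assume $S<n$, and fix a distribution $\cD$ on $X$.

We bound the expected length of the random stream. The entries of $A_0$ are independent, have mean zero, and are independent of $z$ and $P$. By item 1 of Theorem~\ref{thm:test},
\[
\E\|\vect(A_0)\|_2^2=O\big(q^2R(D^2+n)\big),
\]
and the same bound holds for $(A_0)_P$ and $(A_0)_{-P}$. Apart from these, the batches are made of $O(r^2)$ probes, each representing a vector of expected norm $O(D+\sqrt n)$.

Feeding $v$ takes $\|v\|_1\le\sqrt n\|v\|_2$ updates. By \eqref{eq:par}, the expected length is
\[
O\big(q\sqrt R\cdot\sqrt n\,(D+\sqrt n)\big)=O_K\big((n+D\sqrt n)S^3L^{15}\big).
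\]
Since $L=O_K(\log(2nD))$, for large $C$ the length exceeds $\Lambda$ with probability at most $\eps/2$. The algorithm therefore errs on the random stream with probability at most $\delta+\eps/2$. Lemma~\ref{lem:red} gives a matrix and a decoder with error at most $\delta+\eps$ on $\cD$.

The parameters $d$ and $Q$ do not depend on $\cD$, and there are finitely many inputs, matrices and decoders. By the minimax theorem, some distribution over matrices and decoders has error at most $\delta+\eps$ on every $x\in X$.
\end{proof}

\begin{corollary}\label{cor:tri}
Consider $N$-vertex graphs of maximum degree 2, and the problem of distinguishing triangle-free graphs from graphs with $T$ triangles. For a suitable $T=\Theta(N)$ and every fixed $0<\gamma\le1$, an algorithm with error $1/4$ on length $N^{2+\gamma}$ needs $\Omega(N^{\gamma/3}/\log^6N)$ bits.
\end{corollary}

\begin{proof}
Kallaugher, Kapralov and Price~\cite{KKP} proved that a linear sketch for this problem with error $1/3$ needs $\Omega(N^{1/3})$ bits (see also the statement in~\cite{KP}). Here $n=\binom N2$ and $D=\sqrt N$. If $S\le N^{\gamma/3}/\log^6N$, then Theorem~\ref{thm:main} applies for large $N$. It gives a sketch of $O(S\log N)=o(N^{1/3})$ bits, a contradiction.
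\end{proof}

\subsection{Strict turnstile streams}

As in~\cite{AHLW}, we pass to strict streams by shifting the whole stream upwards.

\begin{theorem}\label{thm:strict}
For every $\eps>0$ there is $C$ such that the following holds. Let $X\subseteq\{0,\dots,M\}^n$ with $M\ge1$. Suppose an $S$-bit algorithm has error $\delta$ on all strict streams of length at most $CnMS^4\log_2^{22}(2nM)$. Then the conclusion of Theorem~\ref{thm:main} holds with $D=M\sqrt n$.
\end{theorem}

\begin{proof}
As before, assume $S<n$ and fix $K$ and $\cD$. By item 2 of Theorem~\ref{thm:test} and a union bound, with probability $1-\eps/2$ all coordinates of all vectors in the slots have absolute value $O_\eps(ML)$. Assume this event.

Between batches, the current vector is $\vect(A')$ for a matrix $A'$ whose entries have absolute sum $O(Rq)$. Within a batch, each coordinate moves monotonically. Hence no coordinate ever exceeds some fixed integer $T=O_\eps(RqML)=O_\eps(MS^4L^{22})$ in absolute value. The length of the stream is $O(nT)$.

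Modify the algorithm as follows. Its new start state is the one reached by feeding $(T,\dots,T)$. Its new output function first feeds $-(T,\dots,T)$ and then outputs. This is again an $S$-bit algorithm. On the event above, it runs the original algorithm on a strict stream of length $O(nT)$ with the same sum. So it errs on the random stream with probability at most $\delta+\eps/2$. We conclude by Lemma~\ref{lem:red} and the minimax theorem.
\end{proof}

\subsection{The logarithmic factor is necessary}

\begin{theorem}\label{thm:log}
Let $M$ be large, $n=\lceil\log_2M\rceil$ and $X=\{0,\dots,M\}^n$. Consider the problem of outputting $y\in X$ with $\|x-y\|_1<M/16$. For every constant $c$, it has an algorithm with $S=O_c(\log M\log\log M)$ bits and error $1/10$ on length $\Lambda=M\log^cM$. Every linear sketch for it with error $1/3$ has $\Omega(\log^2M)$ bits.
\end{theorem}

With $c=20$, the algorithm satisfies the hypothesis of Theorem~\ref{thm:main} for large $M$. So the size $O(S\log(nD))$ in that theorem cannot be improved in general by more than a factor $O(\log\log(nD))$.

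\begin{proof}
The algorithm keeps each update independently with probability $p=10^6n\Lambda/M^2$. Let $Z\in\Z^n$ be the sum of the kept updates. Then $\E\|Z/p-x\|_1\le\sqrt{n\Lambda/p}=M/1000$. With probability at least $9/10$, we thus have $\|Z/p-x\|_1\le M/32$, and the point of $X$ nearest to $Z/p$ is a valid output. In this event $Z_i\in[-pM,2pM]$ for all $i$. So it suffices to store each $Z_i$ modulo $\lceil3pM\rceil+1$, which takes $O_c(\log\log M)$ bits. The position counter adds $O(\log M)$ bits.

For the lower bound, fix a matrix $\Theta$ and a decoder that succeed on a set $\mathcal G\subseteq X$ with $|\mathcal G|\ge\frac23|X|$. Suppose $Q^d\le(M/4n)^n$. Then two vectors in $\{0,\dots,\fl{M/4n}\}^n$ have the same sketch. Some multiple $w$ of their difference satisfies $\Theta w=0$ and $M/8<\|w\|_1\le M/4$.

No output is valid for both $x$ and $x+w$, so $\mathcal G$ and $\mathcal G+w$ are disjoint. Both lie in $X\cup(X+w)$, which has at most $\frac54|X|$ elements. This gives $|\mathcal G|\le\frac58|X|$, a contradiction. Hence $d\log_2Q\ge n\log_2(M/4n)$.
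\end{proof}

\appendix
\section{Tools from probability theory}\label{app}

\begin{fact}[Poisson distribution]\label{f:pois}\leavevmode
\begin{enumerate}
\item A sum of independent Poisson variables is Poisson, and the means add.
\item Among $\mathrm{Pois}(\lambda)$ independent samples of a distribution $\mu$, the numbers of occurrences of the different values $x$ are independent, with laws $\mathrm{Pois}(\lambda\mu(x))$.
\item A bit with mean $p$ is within statistical distance $p^2$ of $\mathrm{Pois}(p)$.
\end{enumerate}
\end{fact}

\begin{fact}[variance]\label{f:var}\leavevmode
\begin{enumerate}
\item If $Z,Z'$ are independent and identically distributed in a Hilbert space, then their expected squared distance is twice the variance of $Z$. The variance is the least expected squared distance from $Z$ to a fixed point.
\item If $Z$ takes values in $\Sc$, then $\sd(Z)^2=1-|\E Z|^2$ and $\sd(Z^2)\le2\sd(Z)$.
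\item For independent $Z_i$ with values in $\Sc$,
\[
\sd\Big(\prod_iZ_i\Big)^2=1-\prod_i\big(1-\sd(Z_i)^2\big)\le\sum_i\sd(Z_i)^2 .
\]
\end{enumerate}
\end{fact}

\begin{fact}[information and concentration]\label{f:info}\leavevmode
\begin{enumerate}
\item For distributions $\mu,\mu'$, we have $\SD(\mu,\mu')\le\|\sqrt\mu-\sqrt{\mu'}\|_2\le\sqrt{\KL(\mu\,\|\,\mu')}$. Pinsker's inequality states that $\SD(\mu,\mu')\le\sqrt{\KL(\mu\,\|\,\mu')/2}$.
\item The mutual information $I(V;W)$ is the expected divergence of the law of $W$ given $V$ from the law of $W$.
\item If $V_1,\dots,V_N$ are independent, then $\sum_iI(V_i;W)\le H(W)$.
\item Hoeffding's inequality: the average of $d$ independent variables in $[0,4]$ is below its expectation by more than $t$ with probability at most $\exp(-dt^2/8)$.
\end{enumerate}
\end{fact}

\begin{thebibliography}{99}\small
\bibitem{AHLW} Y. Ai, W. Hu, Y. Li and D. P. Woodruff. New characterizations in turnstile streams with applications. CCC 2016.
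\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. Syst. Sci.}, 1993.
\bibitem{FY} N. Fleming and Y. Yoshida. Distribution-free testing of linear functions on $\R^n$. ITCS 2020.
\bibitem{Gan} S. Ganguly. Lower bounds on frequency estimation of data streams. CSR 2008.
\bibitem{HM} A. W. Harrow and A. Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM}, 2013.
\bibitem{HLS} M. Henzinger, A. Lincoln and B. Saha. The complexity of average-case dynamic subgraph counting. SODA 2022.
\bibitem{HLY} K. Hosseini, S. Lovett and G. Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
\bibitem{JW} R. Jayaram and D. P. Woodruff. Data streams with bounded deletions. PODS 2018.
\bibitem{JLY} C. Jiang, Y. Liu and H. Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv:2604.22052, 2026.
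\bibitem{KKP} J. Kallaugher, M. Kapralov and E. Price. The sketching complexity of graph and hypergraph counting. FOCS 2018.
\bibitem{KP} J. Kallaugher and E. Price. Separations and equivalences between turnstile streaming and linear sketching. STOC 2020.
\bibitem{KMSY} S. Kannan, E. Mossel, S. Sanyal and G. Yaroslavtsev. Linear sketching over $\mathbb F_2$. CCC 2018.
\bibitem{LNW} Y. Li, H. L. Nguyen and D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
\bibitem{MP} U. Meir and A. Paz. Smoothed analysis of dynamic graph algorithms. arXiv:2502.13007, 2025.
\bibitem{SW} M. Soleimanifar and J. Wright. Testing matrix product states. SODA 2022.
\end{thebibliography}

\end{document}
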